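\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Density of hyperbolicity for non-integer criticalities]{Density of hyperbolicity for multicritical interval maps with non-integer criticalities}
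\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hyperbolic maps are dense in the family of multimodal interval maps with $|f'(x)|=\mathrm{const}\cdot\prod_j|x-c_j|^{\alpha_j-1}$, for any number of turning points and arbitrary real criticalities $\alpha_j\ge 1000$. For even integers $\alpha_j$ these maps are polynomials, and the statement is a theorem of Kozlovski, Shen and van Strien. The proof rests on a pull-back argument which does not require a holomorphic extension of the map, and on a closing lemma in the parameter space.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Rigidity and the orders of critical points}
The question whether hyperbolic maps are dense goes back to Fatou. It was answered for real quadratic polynomials by Graczyk and \'Swi\c atek \cite{GS} and by Lyubich \cite{Ly}. Kozlovski, Shen and van Strien settled it for polynomials whose critical points are real and of even order \cite{KSS1}, and then for general real polynomials and smooth maps \cite{KSS2}.

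All of these proofs go through rigidity, and at the center of each is the pull-back argument of Thurston and Sullivan \cite{DH,Su}: lifting a quasiconformal map by holomorphic branched coverings does not change its dilatation. Renormalization theory relies on the same fact. For instance, in the rigidity theorem of Gorbovickis and Yampolsky for multicritical circle maps \cite{GY1}, which was the starting point of this paper, the pull-back argument produces a quasiconformal conjugacy, and McMullen's uniform twisting \cite{McM} then forces this conjugacy to be smooth. For this reason the criticalities in all of the above results are integers.

It has long been expected that this restriction comes from the method only. Real \emph{a priori} bounds hold for all real criticalities \cite{Ma,vSV}, but they are not accompanied by a mechanism of contraction. Hyperbolicity of renormalization was obtained by perturbation for bounded combinatorics and exponents close to integers \cite{GY2,GY3}. For the unimodal family $|x|^\alpha+c$, Levin, Shen and van Strien \cite{LSS} proved transversality for large $\alpha$ under a restriction on the combinatorics. Monotonicity of entropy in this family is announced in the preprint \cite{BR}, which we do not use. We know of no published result on density of hyperbolicity in a multimodal family with non-integer criticalities.

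We prove such a result for any number of critical points and with no restriction on the combinatorics, provided that the criticalities are large.

\subsection{Statements of the main results}
Fix $b\ge1$ and real numbers $\alpha_1,\dots,\alpha_b$. A \emph{generalized polynomial} is a map $f\colon\RR\to\RR$ with $f(\{\pm1\})\subset\{\pm1\}$ and
\begin{equation}\label{eq:gp}
f'(x)=\Lambda\prod_{j=1}^b\sgn(x-c_j)\,|x-c_j|^{\alpha_j-1},\qquad -1<c_1<\dots<c_b<1 .
\end{equation}
Fix also the sign of $\Lambda\neq0$, and let $\cP$ be the set of those generalized polynomials which map $[-1,1]$ into itself. This $b$-dimensional family is parametrized by the critical values $v_j=f(c_j)$. When the $\alpha_j$ are even integers, it is the family of polynomials studied in \cite{KSS1}. A map $f\in\cP$ is \emph{hyperbolic} if each of its critical points converges to a hyperbolic attracting cycle.

\begin{theorem}[{\bf Density of hyperbolicity}]\label{th:main}
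For every $b\ge1$ and all real $\alpha_1,\dots,\alpha_b\ge1000$, hyperbolic maps form an open and dense subset of $\cP$.
\end{theorem}

The analytic tool behind this is a norm on vector fields which is not increased by pull-back (Theorem~\ref{th:pull}). Its nonlinear form is the following.

\begin{theorem}[{\bf Pull-back argument for real criticalities}]\label{th:lift}
For every $K$ there exists $K'$ with the following property. Let $f_k,g_k$, $0\le k<n$, be generalized polynomials, where $f_k$ and $g_k$ have the same criticalities, all of them at least $1000$. Let $h_0,\dots,h_n$ be increasing homeomorphisms of $\RR$ which fix $\pm1$ and satisfy $g_k\circ h_k=h_{k+1}\circ f_k$. If $h_n$ is $K$-quasisymmetric, then $h_0$ is $K'$-quasisymmetric.
\end{theorem}

\begin{remark}
The number $1000$ is not optimal, but our method does not reach small criticalities. We also do not treat inflection points.
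\end{remark}

The norm is defined in \S\ref{sec:norm}, and Theorem~\ref{th:lift} is proved in \S\ref{sec:pull}. In \S\ref{sec:close} we prove a closing lemma: an orbit which almost closes up, relative to the scale at which it passes a critical point, can be closed by a small change of parameters, however small that scale is. In \S\ref{sec:real} we deduce that persistently non-hyperbolic maps have postcritical sets of bounded geometry. In \S\ref{sec:proof} we show that such maps are rigid, which gives a contradiction.

Several ideas are borrowed. The use of contraction on quadratic differentials to prove transversality comes from Thurston \cite{DH}, Tsujii \cite{Ts} and Epstein \cite{Ep}. The alternative between closing an orbit and having bounded geometry organizes Shen's proof of $C^2$ density of hyperbolicity \cite{Sh}, and \S\ref{sec:real} follows his approach. The final step adapts McMullen's uniform twisting \cite{McM}, which was used for multicritical maps in \cite{GY1}.

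\subsection{Notation}
From now on all criticalities are at least $1000$. We write $\Crit$ for the set of critical points, $\HH$ for the upper half-plane, $z=x+iy$, and $d$ for the distance in the metric $|dz|/y$. Positive constants are denoted by $C$ and $\delta$, and $A\asymp B$ means $A/C\le B\le CA$. An interval $J$ is \emph{well inside} an interval $I$ if both components of $I\setminus J$ are longer than $\delta|J|$. Equivalently, $J$ has bounded length in the Poincar\'e metric of $I$.

\section{A norm on vector fields}\label{sec:norm}

\subsection{Weights}
\begin{definition}
A \emph{weight} is a positive integrable function $W$ on $\HH$ such that $U=y^2W$ satisfies
\[
|\log U(z)-\log U(z')|\le 4\,d(z,z').
\]
\end{definition}

We regard $W$ as an area density, so that weights make sense on any conformal or anticonformal copy of $\HH$. A sum of weights is a weight. Each of the functions $y^{-2}e^{-4d(z,z_0)}$ is a weight.

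\begin{lemma}\label{lem:restrict}
The restriction of a weight to a simply connected subdomain is a weight on that subdomain.
\end{lemma}
\begin{proof}
Let $G$ be a univalent self-map of the disk, and let $\theta\le1$ be the hyperbolic norm of its derivative. Pulling $W$ back by $G$ replaces $U$ with $(U\circ G)\theta^2$. Normalize so that $G(z)=a_1z+a_2z^2+\dots$ at a given point. Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ says that the hyperbolic gradient of $\log\theta$ is at most $2(1-\theta)$. So the hyperbolic gradient of $\log((U\circ G)\theta^2)$ is at most $4\theta+4(1-\theta)=4$.
\end{proof}

\begin{lemma}\label{lem:carleman}
Let $W$ be a weight, and let $q(\bar z)=\overline{q(z)}$ and $|q|\le CW$ on $\HH$. If $x\in\RR$ and $q$ is holomorphic in a disk $B(z_0,2\delta r)\subset B(x,r/\delta)$, then $|q|\le C_\delta\,U(x+ir)/r^2$ on $B(z_0,\delta r)$.
\end{lemma}
\begin{proof}
On $B(x,r/\delta)$ we have $|q|\le C_\delta\,U(x+ir)\,r^{-2}(r/|y|)^6$. Apply the sub-mean value inequality to $|q|^{1/12}$.
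\end{proof}

\subsection{Fields and balanced measures}
A \emph{field} is a continuous function $V\colon\CC\to\CC$ such that $V(\bar z)=\overline{V(z)}$, $V(\pm1)=0$, $V(z)=O(|z|\log|z|)$ at infinity, and $\mu=\dbar V$ is bounded. Each bounded $\mu$ on $\HH$ comes from a unique field. Write $V[z,z']$ for the difference quotient of $V$, and let $u=(z_2-z_0)/(z_1-z_0)$. The standard estimates for the Cauchy transform give
\begin{equation}\label{eq:three}
\big|V[z_0,z_1]-V[z_0,z_2]\big|\le C\|\mu\|_\infty\cdot
\begin{cases}|u-1|^{1/2}&\text{if }|u-1|\le1/2,\\ 1+\big|\log|u|\big|&\text{for all }u.\end{cases}
\end{equation}
Our norm is
\[
\|V\|^2=\sup_W\ \int_\HH|\mu|^2W\Big/\int_\HH W,
\]
where the supremum is taken over all weights. Clearly $\|V\|\le\|\mu\|_\infty$, and the mean of $|\mu|^2$ over any hyperbolic unit ball is at most $C\|V\|^2$.

A \emph{balanced measure} is a finite sum $m=\sum m_x\delta_x$ of real point masses on $\RR$ with $\sum m_x=\sum xm_x=0$. It defines an integrable quadratic differential $q_m(z)=\frac2\pi\sum m_x/(x-z)$, and
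\[
\langle V,m\rangle:=\sum m_xV(x)=\Re\int_\HH\mu\,q_m .
\]
Set $\|m\|=\sup\{\langle V,m\rangle:\|V\|\le1\}$.

\begin{lemma}[{\bf Extremal weight}]\label{lem:dual}
Let $m\ne0$ and $q=q_m$. The supremum defining $\|m\|$ is attained, and $\|m\|\asymp\int_\HH|q|$. There is a weight $W$ with $\int W=\|m\|$ and $|q|\le CW$, such that for every field $V$
\begin{equation}\label{eq:defect}
2\big(\|m\|-\langle V,m\rangle\big)=\int_\HH|\mu-\bar q/W|^2\,W+\int_\HH(1-|\mu|^2)\,W .
\end{equation}
\end{lemma}
\begin{proof}
Set $E(W)=\frac12\int(|q|^2/W+W)$. If $\|V\|\le1$, then $\langle V,m\rangle\le E(W)$ for every weight. Consider the weight
\[
W_1(z)=y^{-2}\int_\HH|q(z')|\,e^{-4d(z,z')}\,dx'dy' .
\]
It has mass $C\int|q|$, and $|q|\le CW_1$ by the sub-mean value inequality. Hence $\int|q|\le\|m\|\le E(W_1)\le C\int|q|$.

By the Arzel\`a--Ascoli theorem and Fatou's lemma, $E$ has a minimizer $W$. Multiplying $W$ by constants shows that $\int|q|^2/W=\int W=E(W)$. Adding a small multiple of any weight $W'$ shows that $\int|q/W|^2W'\le\int W'$. Together with the sub-mean value inequality this gives $|q|\le CW$. It also shows that the field with $\mu=\bar q/W$ has norm at most $1$. Its pairing with $m$ is $E(W)$, so $\|m\|=E(W)$. Now \eqref{eq:defect} follows by expanding the square.
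\end{proof}

If $\|V\|\le1$, then both integrals in \eqref{eq:defect} are non-negative.

Let $Y\supset\{\pm1\}$ be a finite set, and let $v$ be a function on $Y$ vanishing at $\pm1$. We denote by $\|v\|_Y$ the supremum of $\langle v,m\rangle$ over balanced measures on $Y$ with $\|m\|\le1$. Since $\|m\|\le C\int|q_m|$, estimate \eqref{eq:three} holds for real triples with $\|V\|$ in place of $\|\mu\|_\infty$, and for triples in $Y$ with $\|v\|_Y$.

\section{The pull-back argument}\label{sec:pull}

\subsection{Generalized polynomials as Schwarz--Christoffel maps}
Dots will denote derivatives along a variation of $f$ in the class \eqref{eq:gp}. Note that
\[
\varrho:=\dot f'/f'=\dot\Lambda/\Lambda-\sum_j(\alpha_j-1)\,\dot c_j/(x-c_j).
\]

\begin{lemma}\label{lem:param}
The lengths of the images of the $b+1$ components of $[-1,1]\setminus\Crit$ are global analytic coordinates for $(|\Lambda|,c_1,\dots,c_b)$, and they take all positive values.
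\end{lemma}
\begin{proof}
If all these lengths have zero derivative, then $\varrho$ has $b+1$ zeros, so $\varrho=0$. If $(c_j)$ tends to the boundary of the simplex, then some component shrinks while another does not, and the ratio of their images tends to $0$. Modulo scaling we thus have a proper local diffeomorphism between open simplices, which is a diffeomorphism.
\end{proof}

The metric $|\Lambda|\prod|z-c_j|^{\alpha_j-1}|dz|$ makes $\overline\HH$ a complete, simply connected flat surface. Its boundary is polygonal, with the angle $\pi\alpha_j>\pi$ at $c_j$. By the Gauss--Bonnet formula, the rays normal to the boundary do not meet. So the surface consists of a half-strip over each side and a sector of angle $\pi(\alpha_j-1)$ at each corner.

A half-strip together with the adjacent quarter-planes is a half-plane, which we call a \emph{tile}. The $b+1$ tiles are disjoint, and $f$ extends from each lap to a conformal map of its tile onto the upper or lower half-plane. In particular, an inverse branch of a composition of generalized polynomials which is defined on an interval $I$ extends univalently to $\CC\setminus(\RR\setminus I)$.

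Let $\Omega_j$ be the union of the two tiles adjacent to $c_j$ and the sector between them, and write $\alpha=\alpha_j$. This is a flat sector of angle $\pi\alpha$. It has a logarithmic coordinate
\[
\zeta=t+is,\qquad 0<s<\pi\alpha,
\]
in which $f=v_j\pm e^{\zeta}$ on the right tile $\{s<\pi\}$, and $f=v_j\pm e^{\zeta-i\pi\alpha}$ on the left one. We call $e^{\zeta/\alpha}\colon\Omega_j\to\HH$ the \emph{chart} at $c_j$; it extends conformally to a neighborhood of $c_j$. Set
\[
\Sigma=\{|\arg z-\pi/2|<\pi/10\},
\]
and let $\Sigma_j\subset\Omega_j$ be the preimage of $\Sigma$ under the chart.

On the two laps adjacent to $c_j$, the function $Y_j=-(\dot f-\dot v_j)/f'$ equals $-S^{-1}\int_{c_j}^zS\varrho$, where $S=\prod(z-c_i)^{\alpha_i-1}$. Thus $Y_j$ is holomorphic in $\HH$ and near $c_j$. It satisfies $Y_j(c_j)=\dot c_j$ and $Y_j=O(|z|)$ at infinity.

\subsection{Pull-back does not increase the norm}
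On the tiles a field can be pulled back holomorphically. If $\alpha_j$ is not an even integer, the continuations of this pull-back from the two sides of $\Omega_j$ do not match. We join them through their common angular average.

\begin{theorem}\label{th:pull}
Let $f$ be a generalized polynomial, let $V$ be a field, and let $\dot f$ be the variation with $\dot v_j=V(v_j)$. There is a field $f^*V$, with $\tilde\mu=\dbar f^*V$, which has the following properties.
\begin{enumerate}[(i)]
\item On the laps and tiles $f^*V=(V\circ f-\dot f)/f'$, and $f^*V(c_j)=\dot c_j$.
\item In the chart at $c_j$, the function $\tilde\mu(z)\,\bar z/z$ is real on $\Sigma$.
\item $\|f^*V\|\le\|V\|$. Moreover, let $\|V\|\le1$, let $W$ be a weight, and let $\psi=\psi(t)$ be a function on $\Sigma_j$ with $0\le\psi\le1/2$ and $|\psi'|\le1/10$. Then
\begin{equation}\label{eq:psi}
\int_{\Sigma_j}\psi\,(1-|\tilde\mu|^2)\,W\le\int_\HH(1-|\tilde\mu|^2)\,W .
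\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Construction.} Fix $j$ and set
\[
\Phi(\zeta)=\frac{V(v_j\pm e^\zeta)-V(v_j)}{\pm e^{\zeta}}=A+iB,\qquad \nu=\dbar\Phi .
\]
These functions are $2\pi$-periodic in $s$, with $A$ even and $B$ odd, and $|\nu(\zeta)|=|\mu(v_j\pm e^\zeta)|$. Let $a(t)$ and $n(t)$ be the means of $\Phi$ and $\nu$ over a period. Both are real, and $a'=2n$. Set
\[
Z=\Phi-a,\qquad \omega=\dbar Z=\nu-n,\qquad Z^*(t)=\sup_s|Z| ,
\]
and let $\sigma(t)^2$ be the mean of $|\omega|^2$ over a period. By \eqref{eq:three}, $Z$ is bounded.

Let $s_0=200\pi$. Let $\chi(s)$ equal $1$ for $s\le s_0$, vanish for $s\ge s_0+2\pi$, and be linear on the \emph{layer} between these values. For $0\le s\le\pi\alpha/2$ set
\[
\tilde\Phi=a+\chi Z-i\int_0^s\chi'(s')\,B(t,s')\,ds' .
\]
Since $B$ has mean zero, $\tilde\Phi=\Phi$ below the layer and $\tilde\Phi=a$ above it. Extend $\tilde\Phi$ to the whole strip by $\tilde\Phi(t,\pi\alpha-s)=\overline{\tilde\Phi(t,s)}$. On $\Omega_j$ define the vector field $f^*V=\tilde\Phi\,\partial_\zeta+Y_j$. On both tiles it is given by (i), so the definitions for different $j$ agree.

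Using $B_t=2\Im\omega-A_s$, we compute
\[
\tilde\nu:=\dbar\tilde\Phi=n+\chi\omega+i\eta,
\]
where $\eta$ is real, is supported on the layer, and is given there by
\[
2\eta=\chi'\Big(2\Re Z(t,s)-\Re Z(t,s_0)-2\int_{s_0}^s\Im\omega\Big).
\]
Since $\omega$ has mean zero, the last integral is at most $\pi\sigma$ in absolute value. Hence
\begin{equation}\label{eq:eta}
|\eta|\le Z^*/4+\sigma/2 .
\end{equation}
Thus $f^*V$ is a field. On $\Sigma_j$ we have $s\ge0.4\pi\alpha\ge2s_0$ and $\tilde\nu=n$, which gives (ii).

\emph{The weighted estimate.} Let $W_\psi=(1-\psi1_{\Sigma_j})W$. Both claims in (iii) follow if $\int|\tilde\mu|^2W_\psi\le\int W_\psi$ whenever $\|V\|\le1$. For this we bound the left side by a sum of integrals $\int|\mu|^2W'$, where the $W'$ are weights of total mass $\int W_\psi$.

Consider one half $\{0<s<\pi\alpha/2\}$ of a strip. Let $w$ and $w_\psi$ be the densities of $W$ and $W_\psi$ in the coordinate $\zeta$. The hyperbolic metric of the strip is $|d\zeta|/(\alpha\sin(s/\alpha))$. By Lemma~\ref{lem:restrict}, for $s\ge s_0$ we have
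\[
|\nabla\log w|\le\frac{6}{\alpha\sin(s/\alpha)}\le\frac{6}{1000\sin(\pi/5)}<\frac1{50}.
\]
Set $w_0(t)=w(t,s_0)$ and $G(t)=\int(1-\chi)w_\psi\,ds$. Then $w\le1.14\,w_0$ on the layer, and
\begin{equation}\label{eq:G}
G\ge w_0\int_{2\pi}^{200\pi}e^{-u/50}du\ge44\,w_0,\qquad |G'|\le G/4 .
\end{equation}

Let $\|\cdot\|_0$ be the norm of $L^2(w_0\,dt)$. The Fourier coefficients in $s$ satisfy $Z_k'-kZ_k=2\omega_k$ for $k\neq0$. Since $Z_k$ is bounded, it is the convolution of $2\omega_k$ with a one-sided exponential of rate $|k|$. Therefore $\|Z_k\|_0\le2\|\omega_k\|_0/(|k|-1/100)$. By the Cauchy--Schwarz inequality $\|Z^*\|_0\le4\|\sigma\|_0$, and \eqref{eq:eta} gives
\begin{equation}\label{eq:layer}
\iint_{\rm layer}(|\omega|^2+2\eta^2)\,w\le1.14\cdot2\pi\,(1+2\cdot1.5^2)\,\|\sigma\|_0^2\le40\,\|\sigma\|_0^2\le\int\sigma^2G\,dt .
\end{equation}
By convexity, and because $n$ is real,
\[
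|\tilde\nu|^2\le\chi|\nu|^2+(1-\chi)n^2+(|\omega|^2+2\eta^2)1_{\rm layer}.
\]
The mean of $|\nu|^2$ over $0<s<\pi$ is $n^2+\sigma^2$. So \eqref{eq:layer} yields
\begin{equation}\label{eq:transport}
\iint|\tilde\nu|^2w_\psi\le\iint\chi\,|\nu|^2w+\iint_{0<s<\pi}|\nu|^2\,G/\pi .
\end{equation}

Each strip $k\pi<s<(k+1)\pi$ is identified with a half-plane by $v_j\pm e^\zeta$. For $k<200$ the density $\chi w=w$ is a weight on this strip, by Lemma~\ref{lem:restrict}. Fold the two strips of the layer onto $\{0<s<\pi\}$, and add their densities $\chi w$ to $G/\pi$. On the layer $|\nabla(\chi w)|\le w_0/4$. By \eqref{eq:G} the sum $w'$ therefore satisfies $|\nabla\log w'|\le1$. Hence $\sin s\,|\nabla\log(w'\sin^2s)|\le3$, and $w'$ is a weight.

The right side of \eqref{eq:transport} thus has the required form, and its total mass is $\iint w_\psi$. It remains to sum over all half-strips, counting each tile once.
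\end{proof}

\subsection{Proof of Theorem~\ref{th:lift}}\label{sec:lifts}
Extend $h_n$ to a real-symmetric quasiconformal map, and multiply its Beltrami coefficient by $\tau\in[0,1]$. This gives a path $h_n^\tau$ from the identity to $h_n$ which fixes $\pm1$. It satisfies $\partial_\tau h_n^\tau=V_n^\tau\circ h_n^\tau$, where $V_n^\tau$ is a field with $\|\dbar V_n^\tau\|_\infty\le C(K)$; see \cite{Ah}.

Suppose that $h^\tau_{k+1}$ has been defined. By Lemma~\ref{lem:param} there is a unique generalized polynomial $f_k^\tau$ of the same type as $f_k$ whose critical values are the $h_{k+1}^\tau$-images of those of $f_k$. Define the increasing homeomorphism $h_k^\tau$ by
\[
f_k^\tau\circ h_k^\tau=h_{k+1}^\tau\circ f_k .
\]
Then $h_k^0=\mathrm{id}$ and $h_k^1=h_k$. Differentiating in $\tau$, we see that the velocity of $h_k^\tau$ is the restriction to $\RR$ of $V_k^\tau=(f_k^\tau)^*V_{k+1}^\tau$. Hence $\|V_k^\tau\|\le C(K)$ for all $k$.

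Let $\lambda(\tau)$ be the logarithm of the ratio of the $h_0^\tau$-images of two adjacent intervals of equal length. By \eqref{eq:three} we have $|\lambda'|\le C(K)(1+|\lambda|)$. Since $\lambda(0)=0$, the value $\lambda(1)$ is bounded in terms of $K$. \qed

\section{A closing lemma}\label{sec:close}

In this section $f$ ranges over a compact subset of the interior of $\cP$, and constants may depend on this subset. For a balanced measure $m$, define the balanced measure $f_*m$ by $\langle V,f_*m\rangle=\langle f^*V,m\rangle$. It is supported on the image of the support of $m$, the critical values, and $\pm1$. By Theorem~\ref{th:pull}, $\|f_*m\|\le\|m\|$. Below, $W=U/y^2$ is the extremal weight of $m$, and $q=q_m$.

\subsection{Definite contraction at an isolated critical point}

\begin{lemma}\label{lem:gap}
There exists $\kappa>0$ such that the following holds for every critical point $c$ and all small $r>0$. If $m$ has no atoms in $0<|x-c|<r$, then
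\[
\|f_*m\|\le\|m\|-\kappa\,U(c+ir).
\]
\end{lemma}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $U(c+ir)=1$ and $\|m\|-\|f_*m\|\to0$. Let $V$ be extremal for $f_*m$, and apply \eqref{eq:defect} to $f^*V$. Both integrals tend to $0$.

Pass to the chart at $c$, rescaled so that $q$ has no poles in $0<|z|<1$ and the unit disk corresponds to a neighborhood of size comparable with $r$. By Lemmas~\ref{lem:restrict} and \ref{lem:carleman}, along a subsequence $W$ converges to a positive function on $\HH$, and $q$ converges in the punctured disk. The limit $q_\infty$ has at most a simple pole at $0$.

Since the first integral tends to $0$, Theorem~\ref{th:pull}(ii) shows that $z^2q_\infty$ is real on $\Sigma\cap\{|z|<1\}$. So it is constant, and the constant is $0$. Therefore $\tilde\mu\to0$ in $L^2_{\rm loc}(\Sigma\cap\{|z|<1\})$. Fix $\psi\not\equiv0$ with compact support in $0<|z|<1$. Then the left side of \eqref{eq:psi} has a positive limit, while the right side tends to $0$.
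\end{proof}

Let $X\subset[-1,1]$ be a finite set containing $\Crit\cup\{\pm1\}$. All functions on finite sets below are assumed to vanish at $\pm1$. Given a function $u$ on $X$, let $\dot f$ be the variation with $\dot v_j=u(c_j)$, and set
\[
Tu(c_j)=\dot c_j,\qquad Tu(x)=\big(u(x)-\dot f(x)\big)/f'(x)\quad\text{for }x\in X\setminus\Crit .
\]
Thus $Tu(x)$ is the velocity of $x$ which gives the velocity $u(x)$ to its image. For a function $v$ on $f(X)\cup\{\pm1\}$ and a balanced measure $m$ on $X$ we have
\[
\langle T(v\circ f),m\rangle=\langle v,f_*m\rangle .
\]

\begin{lemma}\label{lem:atom}
Let $c$ be a critical point of criticality $\alpha$, let $r$ be small, and let $x_*\in X$ satisfy $|x_*-c|\le r$. Assume that each of the points $c$ and $x_*$ is at distance at least $\delta r$ from the other points of $X$. Then for every balanced measure $m$ on $X$,
\[
|\langle T1_{x_*},m\rangle|\le C_\delta\,r^{-\alpha}\,U(c+ir).
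\]
\end{lemma}
\begin{proof}
If $x_*\ne c$, the left side is $|m_{x_*}/f'(x_*)|$. By Lemma~\ref{lem:carleman} and Cauchy's formula, $|m_{x_*}|\le C\,U(c+ir)/r$, and the estimate follows.

Let $x_*=c=c_j$. Then $T1_c=-\dot f/f'$ off the critical points, where $\dot v_j=1$ and $\dot v_i=0$ for $i\ne j$. This function extends holomorphically to $\HH$ cut along the ray $\{s=\pi\alpha/2\}$ of $\Omega_j$. Indeed, it equals $Y_i$ on $\Omega_i$ for $i\neq j$, and on each half of $\Omega_j$ it differs from $Y_j$ by a unimodular multiple of $e^{-\zeta}\partial_\zeta$.

Choose $t_0$ so that the arc $\{t=t_0\}$ lies at distance about $\delta r/2$ from $c$; then $e^{t_0}\asymp r^\alpha$. On $\{t<t_0\}$ replace our function by $Y_j$. The resulting piecewise holomorphic vector field agrees with $T1_c$ on $X$. In the coordinate $\zeta$ it has jumps of size $O(e^{-t})$, along the arc and along the part of the ray with $t>t_0$.

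On these curves $|q|\le C\,U(c+ir)\,e^{4(t-t_0)/\alpha}$ in the coordinate $\zeta$, by Lemma~\ref{lem:carleman} and the definition of a weight. Cauchy's formula now bounds the pairing by $Ce^{-t_0}U(c+ir)$.
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{lem:onto}
For every function $\beta$ on $X$ there is a function $v$ on $X\cup f(X)$ such that $v-T(v\circ f)=\beta$ on $X$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gap} and compactness, there is $\lambda<1$ such that $\|f_*m\|\le\lambda\|m\|$ for all balanced measures on $X$. Let $v_0$ be a norm-preserving extension of $\beta$ to $X\cup f(X)$, which exists by the Hahn--Banach theorem. Let $v_{k+1}$ be such an extension of $T(v_k\circ f)$. The series $v=\sum v_k$ converges and solves the equation.
\end{proof}

A \emph{relation} for a critical point $c$ is a condition that $f^k(c)$ be a given critical point or a given hyperbolic periodic point. Here $k\ge1$, and none of $f(c),\dots,f^{k-1}(c)$ is critical.

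\begin{corollary}\label{cor:trans}
\begin{enumerate}[(a)]
\item Relations for $l$ distinct critical points define, locally, a submanifold of $\cP$ of codimension $l$.
\item If $x\in(-1,1)$ has minimal period $k$ and multiplier $1$, then some variation of $f$ moves $f^k(x)$ with non-zero speed.
\end{enumerate}
\end{corollary}
\begin{proof}
Include the orbits in question in $X$. For (a), the choice $\beta=T1_c$ gives a variation which breaks the relation for $c$ to first order and preserves the others. For (b), take $\beta=1_x$, divide the equation at $f^i(x)$ by $(f^i)'(x)$, and sum over the cycle. This gives $\sum_{i<k}\dot f(f^ix)/(f^{i+1})'(x)=1$.
\end{proof}

\subsection{Closing an orbit}

\begin{theorem}[{\bf Closing lemma}]\label{th:close}
For every $f$ in the interior of $\cP$ and every $\delta>0$ there exist $\eps,C>0$ with the following property. Let $X$ be as above, and let $x_*,y,z\in X$. Assume that:
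\begin{itemize}
\item one of the points $x_*,z$ is a critical point $c$, of criticality $\alpha$;
\item $r=|x_*-z|$ lies in $(0,\eps]$;
\item each of $c$ and $x_*$ is at distance at least $\delta r$ from the other points of $X$;
\item $\theta_0:=|f(x_*)-y|/r^\alpha\le\eps$.
\end{itemize}
Then there exist $g\in\cP$ within distance $C\theta_0$ of $f$, and a strictly increasing map $h$ defined on $\hat X=X\cup f(X\setminus\{x_*\})$, such that $h$ fixes $\pm1$,
\begin{equation}\label{eq:state}
h(\Crit f)=\Crit g,\qquad g\circ h=h\circ f\ \text{ on }X\setminus\{x_*\},
\end{equation}
and $g(h(x_*))=h(y)$.
\end{theorem}

Note that the constants depend neither on $r$ nor on the number of points in $X$.

\begin{proof}
Consider the pairs $(g,h)$ which satisfy \eqref{eq:state}. By Lemma~\ref{lem:onto} the linearization of these equations is surjective, so the pairs form a manifold. On it define
\[
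\theta=\frac{g(hx_*)-h(y)}{h(fz)-h(y)} .
\]
At $(f,\mathrm{id})$ we have $|\theta|\asymp\theta_0$. Let $\mathcal N$ be the open set of pairs for which $g$ is close to $f$, the numbers $|\theta|$ and $|hx_*-hz|$ are small, and $h(X)$ satisfies the separation hypothesis strictly with $\delta/2$ in place of $\delta$.

\emph{Claim.} There is a constant $K$ such that at each point of $\mathcal N$ there is a tangent vector with $\dot\theta=1$, for which the velocity of $h(\hat X)$ has norm at most $K$.

To prove the claim we simplify the notation by working at $(f,\mathrm{id})$. Set $e=f(x_*)$ and $y'=f(z)$, so that $|y'-y|\asymp r^\alpha$. Let $v$ be a function on $X$ with $\|v\|_X\le K$. Let $\hat v$ be any extension of $v$ to $\hat X\cup\{e\}$ of norm at most $K$. Define $u=\hat v\circ f$ on $X\setminus\{x_*\}$, and
\[
u(x_*)=(1-\theta)\,\hat v(y)+\theta\,\hat v(y')+(y'-y).
\]
If $Tu=v$, then $\hat v|_{\hat X}$ and the variation $\dot f$ determined by $u$ form the required tangent vector.

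By \eqref{eq:three} we have $|u(x_*)-\hat v(e)|\le C(K|\theta|^{1/2}+1)\,r^\alpha$. Let $m$ be a balanced measure on $X$ with $\|m\|=1$, and set $M=U(c+ir)$. By Lemmas~\ref{lem:gap} and \ref{lem:atom},
\[
\langle Tu,m\rangle\le K(1-\kappa'M)+C'M\,(K|\theta|^{1/2}+1),
\]
where $\kappa'$ and $C'$ depend only on $f$ and $\delta$. The right side is at most $K$ if $K=2C'/\kappa'$ and $|\theta|^{1/2}\le1/K$. So the correspondence $v\mapsto\{Tu\}$ maps the ball $\|v\|_X\le K$ into itself. It has a closed graph and non-empty convex values. Kakutani's theorem gives a fixed point, and the claim follows.

A partition of unity now gives a smooth vector field on $\mathcal N$ with $\dot\theta=1$ and with velocities of norm less than $2K$. Follow its flow from $(f,\mathrm{id})$, forward or backward, so that $|\theta|$ decreases. By \eqref{eq:three} the critical values move with bounded speed, and the logarithm $\lambda$ of any ratio $|hx_2-hx_0|/|hx_1-hx_0|$ satisfies $|\dot\lambda|\le CK(1+|\lambda|)$. Hence, if $\eps$ is small, no two points of $h(\hat X)$ collide, and the trajectory stays in $\mathcal N$ until $\theta=0$.
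\end{proof}

\section{Persistently non-hyperbolic maps have bounded geometry}\label{sec:real}

Hyperbolicity is an open condition. For the rest of the paper we assume that Theorem~\ref{th:main} is false, so that some open subset of the interior of $\cP$ contains no hyperbolic maps.

\subsection{Reduction to constant combinatorics}
The function $f''/f'$ decreases on each lap, so the maps in $\cP$ have negative Schwarzian derivative. We use the following standard facts about such maps; see \cite{dMvS}. The immediate basin of every non-repelling cycle contains a critical point (Singer's theorem). A neutral cycle attracts from at least one side, and from both sides unless it is a non-degenerate saddle-node. There are no wandering intervals.

By Singer's theorem, the \emph{full} map in $\cP$, all of whose critical values are $\pm1$, has only repelling cycles.

Call a critical point \emph{attracted} if it converges to a hyperbolic attracting cycle, and \emph{free} otherwise. Choose a small connected open set $\cU$ of non-hyperbolic maps on which the number of attracted critical points is maximal. All maps in $\cU$ have the same attracted critical points and, up to continuation, the same hyperbolic attracting cycles.

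The multipliers of the cycles in $\{\pm1\}$ are analytic and exceed $1$ at the full map. After shrinking $\cU$ we may therefore assume that these cycles are hyperbolic. By Corollary~\ref{cor:trans}(a) we may also assume that the attracted critical points satisfy no relations.

\begin{lemma}\label{lem:neutral}
Maps in $\cU$ have no neutral cycles.
\end{lemma}
\begin{proof}
It suffices to perturb a neutral cycle to a hyperbolic attracting one, because the latter would attract one more critical point. If the multiplier is $1$, this is done by Corollary~\ref{cor:trans}(b).

Suppose that the multiplier is $-1$. If it is not locally constant, then some nearby map has a hyperbolic attracting cycle of the same or of the doubled period. Otherwise the cycle continues analytically, with multiplier $-1$, along a path leading to the full map. This is impossible.
\end{proof}

Call a free critical point \emph{tied} if its forward orbit hits a critical point, and \emph{independent} otherwise. Choose a map in $\cU$ with the maximal number $l$ of tied critical points. Let $\cM\subset\cU$ be a connected neighborhood of this map in the submanifold defined by its $l$ relations. A free critical point is not periodic, so there is at least one independent critical point. Therefore
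\begin{equation}\label{eq:dim}
\dim\cM=b-l>\#\{\text{attracted critical points}\}.
\end{equation}

By the maximality of $l$, the itineraries of the critical points are constant on $\cM$. Moreover, \emph{all critical orbits of maps in $\cM$ are infinite}. Otherwise some independent point has an eventually periodic itinerary. Then for every map in $\cM$ it converges to a cycle. This cycle is repelling, so the point lands on it. By Corollary~\ref{cor:trans}(a), $\cM$ would be a countable union of hypersurfaces.

For the rest of this section we fix $f\in\cM$. Constants may depend on $f$, and all intervals are assumed to be sufficiently small.

\subsection{Admissible intervals and real \emph{a priori} bounds}
Since $f$ has neither wandering intervals nor neutral cycles, points with finite orbits accumulate at every point outside the attracting basins. Also, all pull-backs of a small interval around such a point are small \cite{dMvS}.

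An open interval $I$ containing a free critical point $c$ is \emph{symmetric} if its endpoints have the same image. It is \emph{admissible} if, in addition, the orbits of its endpoints are finite and avoid $I$. The components of $\bigcup_{k\ge0}f^{-k}(I)$ are the \emph{landing domains} of $I$, and $\cL_x(I)$ denotes the one containing $x$.

If $c$ is recurrent, the first return map to $I$ has a \emph{central branch} $R\colon I'\to I$, where $c\in I'$. A pull-back of $I$ which contains a critical point is admissible. If it contains $c$, then it lies in $I'$. We call $I$ \emph{periodic} if $I'=I$.

The \emph{principal nest} of $I$ is given by $I^0=I$ and $I^{k+1}=(I^k)'$. Level $k$ is \emph{central} if the first return of $c$ to $I^k$ lies in $I^{k+1}$. It is \emph{terminal} if it and all later levels are central. In that case the nest converges to a periodic interval $J$, and $\omega(c)\cap I^k\subset\overline J$.

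We quote two results of van Strien and Vargas \cite[Theorems A and B]{vSV}, which hold for arbitrary real criticalities.
\begin{enumerate}[(R1)]
\item If level $k-1$ is not central, then $I^{k+1}$ is well inside $I^k$. In particular, a principal nest either shrinks to a point or has a terminal level.
\item If $A\subset I$ are admissible and $A$ is well inside $I$, then $\cL_x(A)$ is well inside $\cL_x(I)$ whenever it is defined.
\end{enumerate}

A \emph{chain} is a sequence of intervals $(G_t)_{t=0}^p$ in which $G_t$ is a component of $f^{-1}(G_{t+1})$. Its \emph{order} is the number of $t<p$ for which $G_t$ contains a critical point. The chain of a first landing or of a first return consists of disjoint intervals $G_0,\dots,G_{p-1}$, so its order is at most $b$. Let $H_t\subset G_t$ be two chains of bounded order. The Koebe principle gives the following.
\begin{enumerate}[(K1)]
\item If $H_p$ has bounded (respectively, small) Poincar\'e length in $G_p$, then so does $H_0$ in $G_0$.
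\item Let $H_p$ be well inside $G_p$, and rescale each $H_t$ to unit size. Then $f^p|H_0$ is a composition of boundedly many maps from a $C^3$-precompact family. The limits of these factors are analytic diffeomorphisms with non-positive Schwarzian derivative, power maps $a_1|x-x_0|^{\alpha_j}+a_0$, and constants. In particular, $|(f^p)'|\le C|H_p|/|H_0|$ on $H_0$.
\end{enumerate}

Here is the first application of the closing lemma.

\begin{lemma}\label{lem:far}
Let $c$ be independent, of criticality $\alpha$. If $y$ has a finite orbit which avoids $(c-r,c+r)$, then $|y-f(c)|\ge\delta r^\alpha$. Consequently $c$ is recurrent, and for every admissible $I\ni c$
\begin{equation}\label{eq:ball}
\cL_{f(c)}(I)\supset\big(f(c)-\delta|I|^\alpha,\ f(c)+\delta|I|^\alpha\big),\qquad |I'|\asymp|I| .
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $|y-f(c)|/r^\alpha$ is very small. Let $X$ consist of $\Crit\cup\{\pm1\}$, the orbits involved in the $l$ relations, the orbit of $y$, and the point $z=c+r$. Theorem~\ref{th:close} with $x_*=c$ gives a map in $\cM$ with a finite critical orbit, which is impossible.

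If $f(c)$ lay in no landing domain of an admissible $I$, then it would be a limit of points whose orbits are finite and avoid $I$. Indeed, take a nearby point with a finite orbit; if that orbit enters $I$, replace the point by an endpoint of its landing domain. So $c$ is recurrent. The first assertion, applied to the endpoints of $\cL_{f(c)}(I)$, gives \eqref{eq:ball}.
\end{proof}

\subsection{Limits of renormalizations have only repelling cycles}

\begin{lemma}\label{lem:limit}
Let $c$ be a recurrent free critical point. Let $J_n\ni c$ be symmetric intervals with $|J_n|\to0$, and let $R_n=f^{p_n}$. Assume one of the following.
\begin{enumerate}[(A)]
\item $J_n$ is periodic, with return map $R_n$.
\item $R_n$ is the central branch for an admissible interval $I_n$, the interval $J_n\subset I_n'$ is well inside $I_n$, and $R_n(J_n)$ lies within $o(|J_n|)$ of $J_n$.
\end{enumerate}
Rescale $J_n$ to a fixed interval $J$. Then a subsequence of $R_n$ converges in $C^3$ on a neighborhood of $\overline J$. The limit $R$ maps $\overline J$ into itself, and all its cycles in $\overline J$ are repelling.
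\end{lemma}
\begin{proof}
In case (B), precompactness follows from (K1) and (K2).

In case (A) we use the usual shortest interval argument. Write $p=p_n$. The intervals $\Delta_i=\bigcap_kf^{i+kp}(\overline{J_n})$ have disjoint interiors and are permuted cyclically by $f$. The interval $\Delta_0$ contains $c$ and an endpoint of $J_n$. Let $G$ be the open interval concentric with the shortest $\Delta_i$ and three times as long, and pull it back along the cycle. Each pull-back contains exactly one of the $\Delta_i$. So any $p$ consecutive pull-backs cover each point at most three times, and form a chain of order at most $3b$. By (K1) and symmetry, $J_n$ is well inside the first pull-back which contains $\Delta_0$. Now (K1) and (K2) apply to the next $p$ pull-backs.

Suppose that $w\in\overline J$ is a non-repelling point of $R$, of minimal period $k$. If it attracts from both sides, then for large $n$ the map $f$ has a non-repelling cycle passing within $C|J_n|$ of $c$. This is impossible. In particular $R$ is not constant, so it has negative Schwarzian derivative, and $w$ must be a saddle-node.

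Choose a point $a$ close to $w$ on the attracting side. Let $a_n$ and $w_n$ correspond to $a$ and $w$ under the rescaling. If in case (A) we have $w\in\partial J$, then $R_n$ maps $[a_n,w_n]$ monotonically into itself, which is again impossible.

In the remaining cases there is a point $w_n'=w_n+o(|J_n|)$ with $R_n^k(w_n')=w_n$. Apply Theorem~\ref{th:close} with $x_*=w_n$, $y=f(w_n')$, $z=c$, and
\[
X=\Crit\cup\{\pm1\}\cup\{f^i(w_n'):1\le i\le kp_n\}\cup\{f^i(a_n):0\le i<kp_n\}.
\]
These two orbits visit $J_n$ in case (A), or $I_n$ in case (B), only at times divisible by $p_n$. So the separation hypothesis holds uniformly in $n$, while $\theta_0\to0$.

We obtain maps $g\to f$. Since $h$ preserves the order, $g^{kp_n}$ maps $[h(a_n),h(w_n)]$ monotonically into itself. Thus $g\in\cU$ has a non-repelling cycle of period at least $p_n\to\infty$. This contradicts Lemma~\ref{lem:neutral} and the choice of $\cU$.
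\end{proof}

\begin{corollary}\label{cor:periodic}
Let $J$ be a periodic interval with return map $R$.
\begin{enumerate}[(a)]
\item There is an admissible interval well inside $J$ whose length is comparable with $|J|$.
\item If $E\subset J$ is an interval with $|E|\ge\eta|J|$, then $|R^k(E)|\ge\delta(\eta)|J|$ for all $k\ge0$.
\end{enumerate}
\end{corollary}
\begin{proof}
It suffices to prove this along a sequence which converges as in Lemma~\ref{lem:limit}. The limit has a repelling fixed endpoint, and therefore a fixed point in the interior. The latter is repelling, so it is not $c$ and it persists. It bounds the interval required in (a).

The limit has no wandering intervals and only repelling cycles. So infinitely many iterates of any interval cover the same critical point, and the union of its iterates contains infinitely many cycles. Only finitely many of these cycles are hit by the orbits of the critical points and of the endpoints of the interval. Hence some iterate contains a neighborhood of a repelling periodic point. A small neighborhood of that point is mapped over itself by the return map. This property persists under perturbation, and (b) follows.
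\end{proof}

\begin{lemma}\label{lem:shrink}
Let $(I^k)$ be a principal nest at a recurrent free critical point $c$. If level $k$ is not terminal and $I^k$ is well inside $I^0$, then $I^{k+1}$ is well inside $I^k$.
\end{lemma}
\begin{proof}
Suppose that $|I^{k+1}|/|I^k|\to1$ along a sequence. Let $m\le k$ be minimal such that the levels $m,\dots,k-1$ are central. By (R1) and the hypothesis, $m<k$ and $I^k$ is well inside $I^m$. So case (B) of Lemma~\ref{lem:limit} applies to $J_n=I^{k+1}$ and $I_n=I^m$.

The limit $R$ maps $\partial J$ to a repelling fixed endpoint. Let $J_n^*$ be the symmetric interval bounded by the continuation of this fixed point. If no critical value of $R|\overline J$ lies in $\partial J$, then $R_n(J_n^*)\subset J_n^*$ for large $n$, and level $k$ is terminal. So $R$ maps some critical point $x\in J$ to $\partial J$.

Let $(H_t)$ be the chain used to construct $R$, and write $R$ as a composition as in (K2). Among the factors which are critical along the orbit of $x$, take the last one. It comes from a critical point $c'\in H_t$ of $f$, of criticality $\alpha$. The later factors are local diffeomorphisms along this orbit. Hence there is a point $y$ with
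\[
|y-f(c')|=o(|H_t|^\alpha),\qquad f^{p_n-t-1}(y)\in\partial J_n^* .
\]
The intervals of the first return chain of $I_n$ are disjoint, and the periodic orbit of $\partial J_n^*$ is non-critical in the limit. So the orbit of $y$ stays at distance at least $\delta|H_t|$ from $c'$.

The point $c'$ lies in $\omega(c)$, so it is free. Suppose that it is tied. By the choice of $t$, it hits a critical point no earlier than at time $p_n-t$. Then $f^{p_n-t}(c')$ belongs to a fixed finite set. But this point tends to $c$ and is different from $c$. So $c'$ is independent, and we have a contradiction with Lemma~\ref{lem:far}.
\end{proof}

\begin{lemma}\label{lem:scales}
Let $c$ be a free critical point.
\begin{enumerate}[(a)]
\item For every small $r$ there is an admissible $I\ni c$ with $|I|\asymp r$.
\item If $A\subset I$ are admissible and $|A|/|I|$ is small, then every $\cL_x(A)$ has small Poincar\'e length in $\cL_x(I)$.
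\item If $c$ is independent, then its first return to an admissible $I$ lies at distance at least $\delta|I|$ from $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $c$ be independent. Consecutive intervals of a principal nest are comparable, by \eqref{eq:ball}. If the nest converges to a periodic interval, we continue with Corollary~\ref{cor:periodic}(a). For a tied point, we pull back admissible intervals from the independent point on its orbit.

(b) By (a), we can insert many admissible intervals between $A$ and $I$, each well inside the previous one. Apply (R2) to each consecutive pair.

(c) Let $A$ be admissible and well inside $I$, with $|A|\asymp|I|$. Suppose that $|R(c)-c|\le\eta|I|$ with $\eta$ small. By \eqref{eq:ball} and (K2), we have $|R'(x)|\le C(|x-c|/|I|)^{\alpha-1}$ on $A'$, and $|A'|\asymp|I|$. So $R$ maps the $2\eta|I|$-neighborhood of $c$ into itself and contracts it. Then $c$ is attracted, a contradiction.
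\end{proof}

\subsection{Geometry of the postcritical set}
Fix an independent critical point $c$, of criticality $\alpha$, and set $x_t=f^t(c)$. Call a landing domain \emph{visited} if it contains some $x_t$.

\begin{proposition}\label{prop:size}
Let $c\in A\subset I$ be admissible intervals with $|A|\ge\eta|I|$. Then every visited landing domain $D\subset I$ of $A$ satisfies $|D|\ge\delta(\eta)|I|$.
\end{proposition}
\begin{proof}
Assume that $D\ne A$. Let $j$ be minimal with $x_j\in D$, and let $D_t\ni x_t$ be the chain with $D_j=D$. Then $D_0$ is admissible and $D_0\subset A$.

\emph{Step 1: $|D_0|\asymp|I|$.} Let $j'>j$ be the next time at which the orbit enters $A$. The points of $D_0$ first enter $D$ at time $j$, so $x_t\notin D_0$ for $0<t<j'$. Therefore $f^{j'-1}$ maps $\cL_{x_1}(D_0)$ into a landing domain of $D_0$ which lies in $A$.

The chain from $D_1$ to $A$ has order at most $2b$. If $|D_0|/|A|$ were small, then by Lemma~\ref{lem:scales}(b) and (K1) the interval $\cL_{x_1}(D_0)$ would have small Poincar\'e length in $D_1$. But $D_1$ has an endpoint within $C|D_0|^\alpha$ of $x_1$, so this contradicts \eqref{eq:ball}.

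\smallskip
Choose admissible intervals $I\subset G\subset\hat G$ of comparable lengths, each well inside the next. Let $G_t\ni x_t$ be the chain with $G_j=G$.

\emph{Step 2: if there is no periodic $J$ with $A\subsetneq J\subset\hat G$, then the chain $(G_t)$ has bounded order.} Let $T_1\supset T_2\supset\dots\supset T_N$ be those $G_t$ with $0<t<j$ which contain a given critical point $c'$. Since the intervals are small, $c'\in\omega(c)$ and $c\in\omega(c')$. In particular $c'$ is free and recurrent.

Let $(I^k)$ be the principal nest of $I^0=\cL_{c'}(\hat G)$. By (R2), $T_1$ is well inside $I^0$. If $T_i\subset I^k$, then $T_{i+1}\subset I^{k+1}$.

We claim that at most one $T_i$ lies in a terminal level. Suppose that the nest converges to a periodic interval $J^*$. Then $J=\cL_c(J^*)$ is periodic. The orbit of $\partial J^*$ avoids $J$ and meets the closure of $\hat G$. So $J\subset\hat G$, and hence $J\subset A$. Each interval of the cycle of $J$ then lies in a single landing domain of $A$, so $j$ is less than the period. Thus at most one $x_t$ with $t<j$ lies in $J^*$. If $G_t$ lies in a terminal level, then $x_t\in J^*$, because $x_t\in\omega(c')$ and its orbit is infinite. This proves the claim.

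Apply Lemma~\ref{lem:shrink} to the levels which are smaller than $T_1$. It shows that $|T_{N-1}|/|I^0|$ is exponentially small in $N$. Now
\[
D_1\subset\cL_{x_1}(T_{N-1})\subset\cL_{x_1}(I^0)\subset\cL_{x_1}(\hat G).
\]
The last interval has an endpoint within $C|I|^\alpha$ of $x_1$, and $|D_1|\ge\delta|I|^\alpha$ by Step 1. So $N$ is bounded, by Lemma~\ref{lem:scales}(b).

\emph{Step 3.} Suppose that $|D|/|I|$ is small. Under the hypothesis of Step 2, (K1) shows that $|D_0|/|I|$ is small, contrary to Step 1.

Otherwise, let $J$ be the largest periodic interval with $A\subsetneq J\subset\hat G$, and let $i\le j$ be maximal with $x_i\in J$. If $i<j$, then $J\subset I$, and $j-i$ is the first time at which the orbit of $c$ enters $\cL_{x_j}(J)$. Since $G_i\supset J$, Step 2 with $J$ in place of $A$ shows that the chain $G_i,\dots,G_j$ has bounded order. So in all cases $|D_i|/|J|$ is small. By Corollary~\ref{cor:periodic}(b), $|D_0|/|J|$ is small, which again contradicts Step 1.
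\end{proof}

Let $I_0\supset I_1\supset\cdots$ be admissible intervals around $c$ with
\begin{equation}\label{eq:nest}
\delta\le|I_{n+1}|/|I_n|\le1/2 .
\end{equation}
By Proposition~\ref{prop:size} and (R2), the visited landing domains of $I_{n+1}$ in $I_n$ lie at distance at least $\delta|I_n|$ from $\partial I_n$. For the same reasons, for each fixed $k$ and each $x_t\in I_n$,
\begin{equation}\label{eq:unif}
\cL_{x_t}(I_{n+k})\supset\big(x_t-\delta_k|I_n|,\ x_t+\delta_k|I_n|\big).
\end{equation}
In particular the orbit meets only finitely many return domains of $I_n$, so $I_n$ has finitely many visited landing domains.

Choose a closed interval $\check I_n$, well inside $I_n$, which contains the $\delta|I_n|$-neighborhoods of the visited landing domains of $I_{n+1}$ in $I_n$. Let $D$ be a visited landing domain of $I_n$. Its \emph{core} $\check D$ is the preimage of $\check I_n$ under the first landing map $D\to I_n$. The critical values of this map lie in $\omega(c)\cap I_n\subset\check I_n$, so $\check D$ is an interval. We call it a core of level $n$.

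\begin{proposition}[{\bf Bounded geometry}]\label{prop:geom}
Every core $\check D$ of level $n$ contains a bounded, positive number of cores of level $n+1$. These cores, and the components of their complement in $\check D$, have lengths comparable with $|\check D|$. The set $\omega(c)$ is minimal, and it is the intersection over $n$ of the unions of the cores of level $n$.
\end{proposition}
\begin{proof}
By (K2) the derivative of the landing map on $\check D$ is at most $C|I_n|/|\check D|$. Let $E=\cL_{x_t}(I_{n+1})\subset D$. Then $E$ lies in $\check D$, at distance at least $\delta|\check D|$ from its endpoints. The core $\check E$ contains $\cL_{x_t}(I_{n+2})$, whose length is at least $\delta|\check D|$ by \eqref{eq:unif}. By (K1), $\check E$ is well inside $E$, and different domains $E$ are disjoint.

The cores of a given level are finitely many closed intervals which cover the orbit, and each of them meets it. Every point of a core of level $n$ enters $I_n$. This gives the last statement.
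\end{proof}

Finally, we find preimages of critical points at all scales. A \emph{precritical interval} is an interval which some iterate of $f$ maps diffeomorphically, with bounded distortion, onto a symmetric interval around a critical point. Its \emph{center} is the preimage of that critical point.

\begin{proposition}\label{prop:twist}
For every $x\in\omega(c)$ and every small $r$, there are precritical intervals $E_2\subset E_1\subset(x-r,x+r)$ of length at least $\delta r$, such that $E_2$ lies at distance at least $\delta r$ from the center and from the endpoints of $E_1$.
\end{proposition}
\begin{proof}
Take a core $\check D\ni x$ in $(x-r,x+r)$ with $|\check D|\asymp r$. The landing map on $D$ either has a critical point or covers $c$. In both cases $\check D$ contains a point $\xi$, at distance at least $\delta r$ from its endpoints, which hits a critical point no later than at the landing time.

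Along any sequence of such cores, pass to a limit as in (K2). Consider the first moment at which the limit orbit of $\xi$ meets a critical point. Up to this moment the limit composition is a local diffeomorphism. So $\check D$ contains a precritical interval $E_1$ of length comparable with $r$. It is mapped onto a neighborhood $I$ of a critical point $c'\in\omega(c)$.

Suppose that $c'$ is independent. By Lemma~\ref{lem:scales}(a) and (c), the set $\omega(c')$ has a point in $I$ at a definite distance from $c'$ and from $\partial I$. The first part of the proof, applied to $c'$, gives a precritical interval of definite size near this point.

If $c'$ is tied, we find such an interval near the independent point $c''$ on its orbit. We then pull back to $I$ either this interval or its mirror image with respect to $c''$. In both cases, pulling back from $I$ to $E_1$ gives $E_2$.
\end{proof}

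\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

\subsection{Quasisymmetric conjugacy on the postcritical set}
Consider an attracting cycle of a map in $\cM$. Attach to it its multiplier, and the positions in a linearizing coordinate of fixed iterates of the critical points which it attracts. The coordinate is normalized by one of these positions. The total number of these invariants equals the number of attracted critical points.

By \eqref{eq:dim} and the constant rank theorem, there is a path in $\cM$ with endpoints $f\ne\tilde f$ along which all the invariants are constant. The itineraries of the critical points are constant as well, and there are no wandering intervals. So the local conjugacies given by the linearizing coordinates pull back to a topological conjugacy $H$ between $f$ and $\tilde f$ on $[-1,1]$; see \cite[\S II.3]{dMvS}. The map $H$ is analytic near the attracting cycles.

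Let $P$ be the union of $\{\pm1\}$ with the closures of the orbits of the critical values of $f$. It consists of:
\begin{itemize}
\item finitely many disjoint minimal sets $\omega(c)$ with $c$ independent, whose union we denote by $P^*$;
\item the attracting cycles, and the critical orbits which converge to them;
\item finitely many other isolated points.
\end{itemize}

\begin{lemma}\label{lem:qs}
The map $H|P$ extends to a real-symmetric quasiconformal map of the plane which is conformal near the attracting cycles.
\end{lemma}
\begin{proof}
Let $A\subset I$ be admissible intervals around an independent critical point. Count the visited landing domains of $A$ in $I$. If $|A|/|I|$ is bounded below, this number is bounded, by Proposition~\ref{prop:size}. If $|A|/|I|\to0$, it tends to infinity, by Lemma~\ref{lem:scales}(a) and (c).

The number is preserved by $H$, and the same statements hold for $\tilde f$. So there is a nest $(I_n)$ such that both $(I_n)$ and $(H(I_n))$ satisfy \eqref{eq:nest}. By Proposition~\ref{prop:geom} we obtain two systems of cores, of bounded geometry and with the same combinatorics. The homeomorphism which matches the cores and is affine on the gaps is therefore quasisymmetric (cf.\ \cite{Su}). It agrees with $H$ on $\omega(c)$.

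Use these maps near $P^*$, use $H$ near the attracting cycles, and interpolate smoothly through the remaining points of $P$. The resulting quasisymmetric map has the required extension.
\end{proof}

We will show that $f=\tilde f$, which is the desired contradiction.

\subsection{Pulling back the conjugacy}
Fix a large $n$. Apply the construction of \S\ref{sec:lifts} with all $f_k$ equal to $f$, taking for $h_n$ the map given by Lemma~\ref{lem:qs}. We obtain paths $h_k^\tau$ and $f_k^\tau$, and fields $V_k^\tau$. By induction, $h_k^0=\mathrm{id}$ and $h_k^1=H$ on $P$.

From now on we drop $\tau$ from the notation. \emph{All estimates below are uniform in $n$ and $\tau$.} By \S\ref{sec:lifts} we have $\|V_k\|\le C$, and the maps $h_k$ are uniformly quasisymmetric. In particular, the maps $f_k$ lie in a compact subset of the interior of $\cP$.

\begin{lemma}\label{lem:vanish}
There is $r_*>0$ such that $\dbar V_k=0$ on $B(h_k(w),2r_*)$ for all $k$ and all attracting periodic points $w$ of $f$.
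\end{lemma}
\begin{proof}
Let $\ell$ be a large multiple of the period of $w$. Let $I$ be an interval centered at $w$, sufficiently small in terms of $\ell$. Set $B_k=B(h_k(w),|h_k(I)|)$. Then $\dbar V_n=0$ on $B_n$.

Let $G$ be the inverse branch of $f_{k+\ell-1}\circ\dots\circ f_k$ along the cycle. It is univalent on the disk concentric with $B_{k+\ell}$ of twice the radius. If $\dbar V_{k+\ell}=0$ on $B_{k+\ell}$, then $\dbar V_k=0$ on $G(B_{k+\ell})$, by Theorem~\ref{th:pull}(i).

By the Koebe theorem, $G(B_{k+\ell})$ contains the disk about $h_k(w)$ of radius $\delta|h_k(f^{-\ell}I)|$, with $\delta$ independent of $\ell$. If $\ell$ is large, this disk contains $B_k$, by quasisymmetry. So $\dbar V_k=0$ on $B_k$ for $k\equiv n\pmod\ell$. Every other $k$ is reached from one of these by fewer than $\ell$ pull-backs.
\end{proof}

Fix a critical value $v$ of $f$. Let $m_0$ be the balanced measure on $\{-1,h_0(v),1\}$ with unit mass at $h_0(v)$, and set $m_{k+1}=(f_k)_*m_k$. The measure $m_k$ is supported on the $h_k$-image of a finite subset of $P$ which depends only on $k$. The norms $\|m_k\|$ are bounded and do not increase, and
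\[
\partial_\tau h_0(v)=\langle V_0,m_0\rangle=\langle V_k,m_k\rangle\qquad\text{for all }k\le n .
\]
Let $M_k$ be the integral of $|q_{m_k}|$ over the part of $\HH$ outside the disks $B(h_k(w),r_*)$. Cover $\HH$ by small hyperbolic balls. Lemma~\ref{lem:vanish}, the bound $\|V_k\|\le C$ and the sub-mean value inequality give
\begin{equation}\label{eq:speed}
|\partial_\tau h_0(v)|\le C\,M_k\qquad\text{for all }k\le n .
\end{equation}

\subsection{Twisting gives definite contraction}

\begin{proposition}\label{prop:contract}
For every $\eta>0$ there exists $\kappa>0$ with the following property. For every $k$ there is $k'=k'(k,\eta)>k$ such that, if $n\ge k'$ and $M_k\ge\eta$, then $\|m_{k'}\|\le\|m_k\|-\kappa$.
\end{proposition}
\begin{proof}
Let $q=q_{m_k}$, and let $W=U/y^2$ be the extremal weight of $m_k$. Let $V$ be an extremal field for $m_{k'}$, and set $\nu=\dbar(f_k^*\cdots f_{k'-1}^*V)$. By \eqref{eq:defect},
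\begin{equation}\label{eq:loss}
\int_\HH|\nu-\bar q/W|^2\,W\le2\big(\|m_k\|-\|m_{k'}\|\big).
\end{equation}

Decompose $\CC\setminus h_k(P)$ into Whitney squares. For a square $Q$, let $r_Q$ be its distance to $h_k(P)$, let $x_Q\in h_k(P)$ be a nearest point, and set $z_Q=x_Q+ir_Q$. Fix a small constant $r_1$, and let $r_0<r_1$. Call $Q$ \emph{relevant} if $r_1\le r_Q\le10$, or if $r_0\le r_Q<r_1$ and $x_Q\in h_k(P^*)$.

The function $q$ has at most simple poles and is $O(|z|^{-3})$ at infinity. Only finitely many points of $h_k(P\setminus P^*)$ lie outside the disks $B(h_k(w),r_*/2)$. The mass of $q$ near these points and near infinity is therefore at most $C$ times its mass on the adjacent relevant squares.

The number of poles of $q$ and their mutual distances are controlled in terms of $k$. So we can choose $r_0=r_0(k,\eta)$ such that the squares with $r_Q<r_0$ carry mass at most $\eta/2$. Therefore
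\begin{equation}\label{eq:mass}
M_k\le\eta/2+C\sum_{Q\text{ relevant}}\int_Q|q| .
\end{equation}

To each relevant square we attach precritical intervals $E_2\subset E_1$ from Proposition~\ref{prop:twist}. We choose them so that their $h_k$-images have lengths comparable with $r_Q$ and lie within $Cr_Q$ of $Q$. One fixed pair serves for all squares with $r_Q\ge r_1$. By uniform quasisymmetry, finitely many pairs suffice, and they depend only on $r_0$. We choose $k'$ so that $k'-k$ exceeds all the corresponding times.

Suppose that $f^{k_i}$ maps $E_i$ onto a symmetric interval. Compose $f_{k+k_i-1}\circ\dots\circ f_k$ with the chart of $f_{k+k_i}$ at the corresponding critical point, and rescale so that $h_k(E_i)$ is mapped onto $(-1,1)$. Let $G_i$ be the inverse map. It is univalent on $\CC\setminus\{x\in\RR:|x|\ge1\}$ and uniformly quasisymmetric on $(-1,1)$.

Hence the maps $(G_i-x_Q)/r_Q$ form a normal family whose limits are univalent. Moreover, $G_2(0)=G_1(u)$ for some real $u$ with $\delta\le|u|\le1-\delta$. By Theorem~\ref{th:pull}(i) and (ii),
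\begin{equation}\label{eq:line}
G_i^*\nu\ \text{ is a real multiple of }z/\bar z\text{ at almost every point of }\Sigma .
\end{equation}

Fix a small disk in $\Sigma$. Let $B_Q$ be a hyperbolic ball about $z_Q$, of a fixed large radius, which contains the images of this disk under $G_1$ and $G_2$ or their complex conjugates. We claim that for every $\eps>0$
\begin{equation}\label{eq:local}
\int_Q|q|\le\eps\,U(z_Q)+C_\eps\int_{B_Q}|\nu-\bar q/W|^2\,W ,
\end{equation}
where $C_\eps$ does not depend on $Q$, $k$ or $\eta$.

Suppose not. Take a sequence of counterexamples, normalized so that $x_Q=0$, $r_Q=1$ and $U(z_Q)=1$. By Lemma~\ref{lem:carleman} the functions $q$ are uniformly bounded on $Q$. So the last integral in \eqref{eq:local} tends to $0$, while $\int_Q|q|\ge\eps$. Pass to limits of the maps $G_i$, and of the functions $q$ on $\CC\setminus\RR$.

By \eqref{eq:line}, the holomorphic function $q(G_i(z))\,\big(zG_i'(z)\big)^2$ is real on a disk in the limit. So it equals a real constant $\lambda_i$ on $\CC\setminus\RR$. For $i=1$ this shows that $q$ is bounded near $G_1(u)=G_2(0)$. For $i=2$ we let $z\to0$ and obtain $\lambda_2=0$. So the limit of $q$ is zero, and $\int_Q|q|\to0$ by bounded convergence. This contradiction proves \eqref{eq:local}.

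The balls $B_Q$ have bounded overlap, so $\sum U(z_Q)\le C\int W\le C$. Summing \eqref{eq:local} and using \eqref{eq:loss} and \eqref{eq:mass}, we get
\[
\eta/2\le C\eps+C\,C_\eps\big(\|m_k\|-\|m_{k'}\|\big).
\]
It remains to take $\eps=\eta/(4C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\eta>0$. Since $\|m_0\|\le C$, the norm can drop by $\kappa$ only a bounded number of times. So if $n$ is large enough in terms of $\eta$, then by Proposition~\ref{prop:contract} for every $\tau$ there is $k\le n$ with $M_k<\eta$. By \eqref{eq:speed},
\[
|H(v)-v|=|h_0^1(v)-h_0^0(v)|\le C\eta .
\]
Since $\eta$ is arbitrary, $H(v)=v$ for every critical value $v$ of $f$. Thus $f$ and $\tilde f$ have the same critical values, and $f=\tilde f$ by Lemma~\ref{lem:param}. This contradiction completes the proof.
\end{proof}

\end{document}
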